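\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}
\newtheorem*{Remark}{Remark}
\newtheorem*{Example}{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Nm}{\mathrm N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fP}{\mathfrak P}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}

\title[Aperiodic Rosen Continued Fractions]{Aperiodic Rosen Continued Fractions\\ in the Field $\Q(\lambda_q)$}
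\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Rosen continued fraction of index $q$ has its partial quotients in the field $\Q(\lambda_q)$, where $\lambda_q=2\cos(\pi/q)$. We show that for every even $q\ge 38$, and for $q=14$, $22$, $26$, $28$, $30$, $34$, this same field contains infinitely many inequivalent numbers whose expansion is neither finite nor eventually periodic. We also prove a metrical result: among the elements of $\Q(\lambda_q)$ on a certain conic, the proportion with an eventually periodic expansion tends to zero as $q$ tends to infinity.
\end{abstract}

\maketitle

\section{Introduction}

The regular continued fraction expansion
$$
x=a_0+\cfrac{1}{a_1+\cfrac{1}{a_2+\cdots}}
$$
recognizes the simplest algebraic numbers.

\begin{Theorem}\emph{\textbf{(Euler, Lagrange)}}
The regular continued fraction expansion of a real number $x$ is finite if and only if $x$ is rational. It is infinite and eventually periodic if and only if $x$ is a quadratic irrational.
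\end{Theorem}

In 1954 Rosen \cite{R} replaced the integers $a_n$ by integer multiples of $\lambda=\lambda_q=2\cos\frac{\pi}{q}$, in order to study the Hecke group $G_q$. The approximation properties of his expansions closely parallel the classical ones. For instance, Kraaikamp, Schmidt and Smeets \cite{KSS} found the sharp analogues of the theorems of Borel and Tong. Their results concern the \emph{$G_q$-irrationals}, the numbers whose expansion is infinite. Which numbers these are, and what their expansions look like, is much less clear, even inside the field $\Q(\lambda)$ generated by the partial quotients. The following theorem is due to Leutbecher \cite{L1,L2} in one direction. The other direction combines work of Borho and Rosenberger \cite{BR}, Wolfart \cite{Wo} and others; see \cite{AS}.

\begin{Theorem}\label{th:cusps}
Every number with a finite Rosen expansion lies in $\lambda\Q(\lambda^2)$. The converse holds if and only if $q\in\{3,4,5,6,8,10,12\}$.
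\end{Theorem}

So $\Q(\lambda)$ usually contains $G_q$-irrationals. Some of them have periodic expansions. Rosen noticed that $x=1$ does whenever $q$ is even, and further examples are in \cite{SS,RT,HMTY,AS}. Recently Winsor \cite{Wi} found infinitely many inequivalent ones in $\lambda\Q(\lambda^2)$ for $q=18$. This leads to the question whether every element of $\Q(\lambda)$ has a finite or eventually periodic expansion. The answer is yes for $q\le 6$, and it is conjectured to be yes for $q=7$ and $q=9$; see \cite{HMTY,M,Wi}.

Call an expansion \emph{aperiodic} if it is infinite and not eventually periodic. A congruence can show that an expansion is infinite, and a computation can show that it is periodic. Neither shows that it is aperiodic, since no bound for the length of a possible period is known. To our knowledge, no element of $\Q(\lambda_q)$ has been shown to have an aperiodic expansion, for any $q$. Our first result, proved in Section~\ref{sec:even}, answers the question for all but finitely many even indices.

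\begin{Theorem}\label{th:main}
Let $q$ be even, and suppose that $q\ge 38$ or $q\in\{14,22,26,28,30,34\}$. Then $\Q(\lambda_q)$ contains infinitely many numbers, pairwise inequivalent under $G_q$, whose Rosen expansion is aperiodic.
\end{Theorem}

One such number for $q=14$ is
\begin{equation}\label{eq:example}
\tfrac13\left(-2\lambda^4+\lambda^3+10\lambda^2-2\lambda-10\right)=0.87447\ldots .
\end{equation}
All our examples lie in the set
$$
\mathcal C_q=\left\{\,u+v\lambda \;\middle|\; u,v\in\Q(\lambda^2),\ u^2=1+\lambda^2v(v-1)\,\right\},
$$
which also contains Rosen's periodic example $x=1$. We order the elements $x$ of $\mathcal C_q$ by the Weil height of $(x-e^{-\pi i/q})/(x-e^{\pi i/q})$. In Section~\ref{sec:metric} we show that for large $q$ nearly all of them have aperiodic expansions.

\begin{Theorem}\label{th:metric}
Let $q\ge4$ be even, and let $h_q^-$ be the relative class number of the $q$th cyclotomic field. The elements of $\mathcal C_q$ whose Rosen expansion is finite or eventually periodic have upper density at most
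$$
8^{\varphi(q)/2}\big/\,h_q^- .
$$
\end{Theorem}

Since $\log h_q^-\sim\frac14\varphi(q)\log q$ (see \cite[Theorem~4.20]{Wa}), this bound is $q^{-(1/4+o(1))\varphi(q)}$. In contrast, for $q=4$ and $q=6$ every element of $\mathcal C_q$ is a hyperbolic fixed point of $G_q$.

Both proofs start from a classical fact: a closed geodesic through one half-turn centre passes through a second. This underlies the old proofs of the two-squares theorem by symmetric continued fractions, and Sarnak's study of reciprocal geodesics \cite{Sa}. We show that a second centre would yield a factorization in a cyclotomic field, and we choose $x$ so that no such factorization exists. For Theorem~\ref{th:main} we also use the dihedral reduction of $G_q$ modulo $2$, which comes from \cite{BR,Wo}.

Our method needs the automorphism $\lambda\mapsto-\lambda$, and it says nothing about elements of $\lambda\Q(\lambda^2)$. Whether that smaller set contains numbers with aperiodic expansion (see \cite{Wi}) remains open. In particular, we do not settle any odd index. Nor do we settle the even indices $8$, $10$, $12$, $16$, $18$, $20$, $24$, $32$ and $36$.

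\section{Rosen continued fractions}\label{sec:rosen}

The Rosen map $f_q$ of the interval $[-\lambda/2,\lambda/2)$ is given by $f_q(0)=0$ and
$$
f_q(x)=\frac1{|x|}-\lambda\, r(x),\qquad r(x)=\left\lfloor\frac1{\lambda|x|}+\frac12\right\rfloor\qquad(x\neq0).
$$
As long as $f_q^{n-1}(x)\ne0$, let $\varepsilon_n$ be its sign and put $r_n=r(f_q^{n-1}(x))$. The pairs $(\varepsilon_n:r_n)$ form the \emph{Rosen expansion} of $x$. An arbitrary real number is first moved into the interval by subtracting a multiple of $\lambda$. With matrices acting as M\"obius transformations,
\begin{equation}\label{eq:Mn}
x=M_n\, f_q^n(x),\qquad M_n=\begin{pmatrix}0&\varepsilon_1\\1&r_1\lambda\end{pmatrix}\cdots\begin{pmatrix}0&\varepsilon_n\\1&r_n\lambda\end{pmatrix}.
\end{equation}
If the expansion is infinite, then the convergents $M_n0$ tend to $x$, and their denominators tend to infinity \cite{R}.

Put
$$
S=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad T=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\qquad J=\begin{pmatrix}-1&0\\0&1\end{pmatrix},\qquad R=TS .
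$$
The Hecke group $G=G_q=\langle S,T\rangle$ has index two in $\Delta=\langle S,T,J\rangle$, and $M_n\in\Delta$. We use two standard facts. The Fuchsian group $G/\{\pm I\}$ is the free product of the cyclic groups generated by $S$ and $R$, of orders $2$ and $q$. The group $\Delta/\{\pm I\}$ is the reflection group of the triangle bounded by the geodesics $(0,\infty)$, $(\lambda/2,\infty)$ and $(-1,1)$. Hence the mirror of any reflection in $\Delta$ is a $\Delta$-image of one of these three geodesics.

\begin{Definition}
A real number is \emph{free} if its stabilizer in $G$ is $\{\pm I\}$.
\end{Definition}

\begin{Lemma}\label{lem:free}
A free number has an aperiodic Rosen expansion.
\end{Lemma}

\begin{proof}
If $f_q^n(x)=0$, then $x$ is fixed by $M_nSTS^{-1}M_n^{-1}\in G$. If the expansion has period $k$ after the first $n$ digits, then $f_q^{n+k}(x)=f_q^n(x)$, so $P=M_{n+k}M_n^{-1}$ fixes $x$. The matrices $P^j=M_{n+jk}M_n^{-1}$ are unbounded, so $P^2$ is an element of $G$ other than $\pm I$.
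\end{proof}

\subsection{The circle model}
From now on $q=2p\ge4$ is even. We write
$$
\zeta=e^{\pi i/q},\quad \omega=\zeta^2,\quad F=\Q(\zeta),\quad E=\Q(\omega),\quad L=\Q(\lambda),\quad K=\Q(\lambda^2).
$$
Thus $L$ and $K$ are the maximal real subfields of $F$ and $E$, and $K$ has degree $d=\varphi(q)/2$. The extension $F/E$ is quadratic. Its automorphism $\tau:\zeta\mapsto-\zeta$ sends $\lambda$ to $-\lambda$. Let $E^1=\{t\in E\mid t\bar t=1\}$. By Kronecker's theorem,
\begin{equation}\label{eq:kron}
\text{the units of $\Z[\omega]$ that lie in $E^1$ are the powers of $\omega$.}
\end{equation}

Put $\theta=2/(\omega-1)$. The number $\omega-1$ is a unit unless $q$ is a power of $2$, in which case it is a proper divisor of $2$. So $\theta$ is an algebraic integer which divides $2$ and lies in every prime above $2$. Congruences modulo $\theta$ are taken in the ring of elements of $F$ that are integral at all primes above $2$.

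Identify $(x_1,x_2)\in\R^2$ with $z=x_1-x_2\bar\zeta$, and write $[a,b]$ for the linear map $z\mapsto az+b\bar z$. This map has determinant $a\bar a-b\bar b$ and trace $a+\bar a$, and
$$
[a,b]\,[a',b']=[aa'+b\bar b',\,ab'+b\bar a'].
$$
Since $z-\bar z=x_2(\zeta-\bar\zeta)$ and $\lambda/(\zeta-\bar\zeta)=1+\theta$, one finds
\begin{equation}\label{eq:gens}
R=[\zeta,0],\qquad T=[\omega\theta,\,-1-\theta],\qquad T^{-1}=[-\theta,\,1+\theta].
\end{equation}
The group $G$ is generated by $R$ and $T$, and $\Delta$ is generated by $G$ and $C=-TJ=[0,1]$. A point $x\in\R\cup\{\infty\}$ corresponds to the point
$$
y(x)=\frac{x-\bar\zeta}{x-\zeta}
$$
of the unit circle, on which $[a,b]$ acts by $y\mapsto(ay+b)/(\bar by+\bar a)$. So $R$ acts by $y\mapsto\omega y$, the reflection $C$ by $y\mapsto1/y$, and the half-turn
$$
H=R^p=[i,0]
$$
by $y\mapsto-y$. Let $W$ be the multiplicative group of those $y\in F$ with $y\bar y=1$ which are congruent modulo $\theta$ to a power of $\zeta$.

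\begin{Lemma}\label{lem:mod2}
Let $[a,b]\in G$.
\begin{enumerate}
\item[($i$)] Either $a,b\in\Z[\omega]$, or $a,b\in\zeta\Z[\omega]$.
\item[($ii$)] Modulo $\theta$, the pair $(a,b)$ has the form $(\zeta^j,0)$ or $(0,\zeta^j)$. Call $[a,b]$ \emph{even} in the first case and \emph{odd} in the second. Parity is a homomorphism, $H$ is even, and $S$ is odd.
\item[($iii$)] The two fixed points on the circle of any reflection in $\Delta$ lie in $W$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Parts ($i$) and ($ii$) follow from \eqref{eq:gens} and the product formula, as $S=T^{-1}R$. By ($ii$), every element of $\Delta$ sends $y\in W$ to a number congruent to some $\omega^jy^{\pm1}$. So $W$ is invariant under $\Delta$. It contains the endpoints
$$
y(\infty)=1,\qquad y(0)=\bar\omega,\qquad y(\lambda/2)=-1,\qquad y(\pm1)=\mp\bar\zeta
$$
of the three geodesics bounding the triangle, which gives ($iii$).
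\end{proof}

\subsection{The conic $\mathcal C_q$}
For $x\in L$ put $x^*=-\tau(x)$. Then $y(x^*)=\tau(y(x))$. Checking on the generators shows that
\begin{equation}\label{eq:tau}
\tau(M)=\pm JMJ,\quad\text{and hence}\quad (Mx)^*=Mx^*,\qquad\text{for all }M\in\Delta .
\end{equation}
In particular, an element of $G$ that fixes $x$ also fixes $x^*$.

The equation $y(x^*)=-y(x)$ is equivalent to $2xx^*-\lambda(x+x^*)+2=0$. For $x=u+v\lambda$ with $u,v\in K$, this is the equation defining $\mathcal C_q$. On the other hand, $\tau(y)=-y$ means that $y\in\zeta E$. Therefore
$$
\mathcal C_q=\{x_t\mid t\in E^1\},\qquad\text{where } x_t \text{ is defined by } y(x_t)=\zeta t .
$$
Geometrically, $\mathcal C_q$ consists of those $x\in L$ for which the geodesic from $x^*$ to $x$ passes through the centre of the half-turn $H$.

\section{Aperiodic expansions for even indices $q=2p$}\label{sec:even}

\subsection{The second half-turn}
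We write $v_\fp$ for the valuation at a prime $\fp$ of $E$.

\begin{Lemma}\label{lem:val}
Let $t,t'\in E^1$, and suppose that $B=[a,b]\in G$ sends $x_t$ to $x_{t'}$. Then $t'=ta/\bar a$, and for every prime $\fp$ of $E$
$$
v_\fp(t')=\begin{cases}\phantom{-}v_\fp(t)&\text{if }\fp\nmid a\bar a,\\ -v_\fp(t)&\text{if }\fp\mid a\bar a.\end{cases}
$$
\end{Lemma}

\begin{proof}
Put $y=\zeta t$ and $y'=\zeta t'$. By \eqref{eq:tau}, $B$ sends $\pm y$ to $\pm y'$. Thus $\pm ay+b=\bar byy'\pm\bar ay'$ for both signs, and so
\begin{equation}\label{eq:ab}
ay=\bar ay',\qquad b=\bar b\,yy' .
\end{equation}
The first equation gives $t'=ta/\bar a$ and settles the primes not dividing $a\bar a$. A prime dividing $a\bar a$ does not divide $b\bar b=a\bar a-1$, and for it the second equation gives $v_\fp(tt')=0$.
\end{proof}

\begin{Proposition}\label{prop:second}
Suppose that $x_t$ is not free. Then it is fixed by a hyperbolic element $M\in G$ for which one of the following holds.
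\begin{enumerate}
\item[(a)] $MH$ is odd.
\item[(b)] $M=B^{-1}HBH^{-1}$, where $B\in G$ sends $x_t$ to some $x_{t'}\in\mathcal C_q$, and $t'/t$ is not a unit.
\end{enumerate}
\end{Proposition}

\begin{proof}
Put $y=\zeta t$. The stabilizer of $y$ in $G/\{\pm I\}$ also fixes $-y$. Being discrete and nontrivial, it is generated by a hyperbolic element $M$. Since $H$ interchanges $y$ and $-y$, we have $HMH^{-1}=M^{-1}$. The element $MH$ interchanges these two points as well, so it has trace zero, and has order two in $G/\{\pm I\}$. In a free product every element of finite order is conjugate into a factor. Hence $MH$ is conjugate to $\pm S$ or to $\pm H$. In the first case (a) holds.

In the second case, after changing the sign of $M$ if necessary, $MH=B^{-1}HB$ with $B\in G$. Then $H$ interchanges $B(y)$ and $B(-y)$, so $Bx_t\in\mathcal C_q$ by \eqref{eq:tau}. Write $Bx_t=x_{t'}$, and suppose that $t'/t$ is a unit. By \eqref{eq:kron} it equals some $\omega^j$. Then $R^{-j}B$ fixes $y$, so $R^{-j}B=\pm M^k$ for some $k$. As $R$ commutes with $H$, we get
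$$
MH=M^{-k}HM^k=M^{-2k}H .
$$
Thus $M^{2k+1}=I$, which is absurd.
\end{proof}

\subsection{A criterion}
Call $t\in E^1$ \emph{primary} if the ideal $(t)$ is a power of $\fp/\bar\fp$ for some prime $\fp$ of $E$.

\begin{Theorem}\label{th:criterion}
If $t\in E^1$ is primary and $t^2\notin W$, then $x_t$ is free.
\end{Theorem}

\begin{proof}
Put $y=\zeta t$, so that $y^2\notin W$. Suppose that $x_t$ is not free, and apply Proposition~\ref{prop:second}.

In case (a) write $MH=[a,b]$. This map has trace zero, so $\bar a=-a$, and it sends $y$ to $-y$. The equation $ay+b=-y(\bar by+\bar a)$ gives $y^2=-b/\bar b$. Since $[a,b]$ is odd, this lies in $W$, a contradiction.

In case (b), the primes $\fp$ and $\bar\fp$ either both divide the real number $a\bar a$ of Lemma~\ref{lem:val}, or neither does. So $(t')=(t)^{\pm1}$. As $t'/t$ is not a unit, $tt'$ is a unit, hence a power of $\omega$. Therefore $R^jB$ sends $\pm y$ to $\pm1/y$ for a suitable $j$. The element $CR^jBH$ of $\Delta$ then interchanges $y$ and $-y$. It has trace zero and determinant $-1$, so it is a reflection. Let $y_1,y_2$ be its fixed points on the circle. The involution with these fixed points interchanges $u$ and $v$ exactly when
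$$
2uv-(y_1+y_2)(u+v)+2y_1y_2=0 .
$$
Taking $u=y$ and $v=-y$ gives $y^2=y_1y_2$. By Lemma~\ref{lem:mod2}($iii$) this lies in $W$, again a contradiction.
\end{proof}

\begin{Example}
Let $q=14$. Since $2$ has order $3$ modulo $7$, there are two primes above $2$ in $E$, generated by $(1\pm\sqrt{-7})/2$. So
$$
t=\omega^3\,\frac{1+\sqrt{-7}}{1-\sqrt{-7}}
$$
is primary. Its square is not integral at $2$, and so is not in $W$. Here $\zeta t=-(\sqrt7+3i)/4$, which gives
$$
x_t=\cos\frac{\pi}{14}-\frac{4-\sqrt7}{3}\,\sin\frac{\pi}{14}.
$$
Using $2\sin\frac\pi{14}=\lambda^4-5\lambda^2+5$ and $2\sqrt7\sin\frac\pi{14}=2\lambda^3-7\lambda$, we obtain the number \eqref{eq:example}.
\end{Example}

\subsection{Existence for $q\ge38$}
It remains to find numbers $t$ to which the criterion applies.

\begin{Lemma}\label{lem:count}
Let $q$ be as in Theorem~\ref{th:main}, and suppose that $\fp=\bar\fp$ for every prime $\fp$ of $E$ above $2$. Then there is a $z\in\Z[\omega]$, prime to $2$, with $(z/\bar z)^2\notin W$.
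\end{Lemma}

\begin{proof}
Since $\Z[\zeta]=\Z[\omega]\oplus\zeta\Z[\omega]$, no element of $E$ is congruent modulo $\theta$ to an odd power of $\zeta$. So we only need to avoid the powers of $\omega$.

Put $\rho=\omega^2$, a primitive $p$th root of unity. Squaring maps $\Z[\omega]/(2)$ onto its subring $A=\Z[\rho]/(2)$. Hence the residues modulo $2$ of the numbers $(z/\bar z)^2$ form the group $D=\{u/\bar u\mid u\in A^\times\}$. Its order is $|A^\times|/|A_0^\times|$, where $A_0$ is the subring of $A$ fixed by complex conjugation.

First suppose that $q$ is not a power of $2$, so that $(\theta)=(2)$. Then $\rho-\bar\rho$ is prime to $2$. It follows that $A_0=\Z[\rho+\bar\rho]/(2)$, and that the primes $\mathfrak q$ of $\Q(\rho+\bar\rho)$ above $2$ are unramified in $\Q(\rho)$. By hypothesis they are inert. Thus
$$
|D|=2^{\varphi(p)/2}\prod_{\mathfrak q}\left(1+\frac1{\Nm\mathfrak q}\right)>2^{\varphi(p)/2}.
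$$
Since $\omega^p\equiv1\pmod 2$, the ring $A$ contains at most $p'$ powers of $\omega$, where $p'=p$ for odd $p$ and $p'=p/2$ for even $p$. (For even $p$, odd powers of $\omega$ are not in $A$.) So it suffices that $2^{\varphi(p)/2}\ge p'$. This holds for $p\ge256$, because then $\varphi(p)\ge\sqrt p$. It holds for $p<256$ whenever $\varphi(p)\ge16$. The remaining $p$ are at most $42$, and among them the inequality fails only for $p=3,5,6,9,10,12,18$. These values are excluded.

Now suppose that $q$ is a power of $2$, so that $p\ge32$. Then $A$ is the group algebra over $\mathbb F_2$ of a cyclic group of order $p/2$, and $A_0$ has dimension $p/4+1$. Both rings are local, so $|D|=2^{p/4-1}$. Reduction from $\Z[\omega]/(2)$ to $\Z[\omega]/(\theta)$ is two-to-one. So the image of $D$ has at least $2^{p/4-2}>p$ elements, while $\omega$ has at most $p$ distinct powers modulo $\theta$.
\end{proof}

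\begin{proof}[Proof of Theorem~\ref{th:main}]
If some prime $\fp$ above $2$ has $\fp\ne\bar\fp$, let $z$ generate a positive power of $\fp$ and put $t=z/\bar z$. Then every positive power $t^n$ satisfies the hypotheses of Theorem~\ref{th:criterion}.

Otherwise take $z$ as in Lemma~\ref{lem:count}. Only its residue modulo $2$ matters. By Dirichlet's theorem for ray classes we may therefore assume that $z$ generates a prime ideal $\fp$. Put $t=z/\bar z$. Then $t^n$ satisfies the hypotheses of Theorem~\ref{th:criterion} whenever $n>0$ is congruent to $1$ modulo the order of $(\Z[\omega]/(2))^\times$. Also $v_\fp(t)\ne0$, by \eqref{eq:kron}.

In both cases infinitely many of the numbers $x_{t^n}\in L$ are free. By Lemma~\ref{lem:val} no two of them are $G$-equivalent, and by Lemma~\ref{lem:free} their expansions are aperiodic.
\end{proof}

\section{Metrical results}\label{sec:metric}

For $t\in E^1$ write $(t)=\fa/\bar\fa$, with $\fa$ integral and prime to $\bar\fa$. The absolute Weil height of $y(x_t)=\zeta t$ is $(\Nm\fa)^{1/(2d)}$. Call an ideal $\fc$ \emph{invariant} if $\fc=\bar\fc$, and let $\mathcal G$ be the class group of $E$ modulo the classes of invariant ideals. By Hilbert's Theorem~90, $\fa/\bar\fa$ has a generator in $E^1$ if and only if $\fa$ is trivial in $\mathcal G$. There are then $q$ such generators $t$, and the corresponding $x_t$ are permuted cyclically by $R$. So either all of them are free or none is, and we may count ideals $\fa$ instead of elements of $\mathcal C_q$.

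At most one finite prime ramifies in $E/K$, and it is principal \cite[Proposition~2.15]{Wa}. Hence
\begin{equation}\label{eq:G}
|\mathcal G|\ge h_q^- .
\end{equation}

A typical $\fa$ has many prime factors, so Lemma~\ref{lem:val} leaves many candidates for $t'$. We first use units to reduce their number to $2^d$. We then show that each candidate is unlikely to have the right class in $\mathcal G$.

\subsection{Units and ideal classes}
Let $U$ be the group of squares of those units $\epsilon$ of $L$ that satisfy $\epsilon\,\tau(\epsilon)=\pm1$. It is free of rank $d$ and stable under $\Gal(L/\Q)$, and $\tau$ acts on it by inversion. For a prime $\fp$ of $E$, choose a prime $\fP$ of $F$ above it and put
$$
U_\fp=\{\epsilon\in U\mid \epsilon\text{ has odd order modulo }\fP\}.
$$
This subgroup does not depend on the choice of $\fP$.

\begin{Proposition}\label{prop:class}
Let $k$ be sufficiently large in terms of $q$. Let $(t)=\fa/\bar\fa$ as above, and suppose that
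\begin{equation}\label{eq:deep}
\bigcap_{\fp\mid\fa}U_\fp\subset U^{2^{k+1}} .
\end{equation}
If $x_t$ is not free, then there is an $\epsilon\in U^{2^k}$ with $\epsilon^2\in\bigcap_{\fp\mid\fa}U_\fp$, such that the ideal
$$
\fb=\prod_{\fp\mid\fa,\ \epsilon\notin U_\fp}\fp^{v_\fp(\fa)}
$$
is different from $(1)$ and trivial in $\mathcal G$.
\end{Proposition}

\begin{proof}
Let $M=[a_0,b_0]$ be given by Proposition~\ref{prop:second}, and let $\epsilon$ be its eigenvalue on the vector $(x_t,1)$. This is a unit of $L$. By \eqref{eq:tau} the other eigenvalue is $\pm\tau(\epsilon)$, so $\epsilon^2\in U$. Equation \eqref{eq:ab}, with $y'=y=\zeta t$, shows that $a_0$ is real and $b_0=y^2\bar b_0$. Hence
$$
\epsilon+\epsilon^{-1}=2a_0,\qquad(\epsilon-\epsilon^{-1})^2=4b_0\bar b_0,
$$
and every prime $\fP$ of $F$ dividing $\fa$ divides $b_0$. So $\epsilon\equiv\pm1$ modulo each such $\fP$, and $\epsilon^2\in\bigcap_{\fp\mid\fa}U_\fp$. By \eqref{eq:deep}, $\epsilon=\pm\eta^{2^k}$ with $\eta\in U$.

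From $(\epsilon-1)^2=2\epsilon(a_0-1)$ we see that $\epsilon$, and hence $\eta$, is congruent to $1$ modulo every prime above $2$. For $k$ large this gives $\eta^{2^k}\equiv1\pmod4$. Then $a_0\equiv1\pmod2$, so $M$ and $MH$ are even. We are therefore in case (b) of Proposition~\ref{prop:second}.

Write $B=[a,b]$. Then $M=[\bar a,-b]\,[a,-b]$ has trace $4a\bar a-2>0$. Thus $\epsilon=\eta^{2^k}$ and
\begin{equation}\label{eq:aa}
4a\bar a=(\epsilon+1)^2/\epsilon .
\end{equation}
This shows that $a\bar a$ is prime to $2$, and that an odd prime $\fp\mid\fa$ divides $a\bar a$ exactly when $\epsilon\equiv-1\pmod\fP$, that is, when $\epsilon\notin U_\fp$. For $\fp\mid2$ we have $U_\fp=U$. Lemma~\ref{lem:val} now gives
$$
(a/\bar a)=(t'/t)=(\bar\fb/\fb)^2 .
$$
Since $t'/t$ is not a unit, $\fb\ne(1)$.

Finally, put $\eta_0=\eta^{2^{k-1}}$. By \eqref{eq:aa}, $|a|=(\eta_0+\tau(\eta_0))/2\in K$. By Lemma~\ref{lem:mod2}($i$), one of $a/|a|$ and $\zeta a/|a|$ lies in $E^1$. Its square generates the ideal $(a/\bar a)$, so it generates $\bar\fb/\fb$. Hence $\fb$ is trivial in $\mathcal G$.
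\end{proof}

The groups $U_\fp$ are governed by Kummer extensions, and the classes in $\mathcal G$ by an unramified extension. The next lemma shows that these extensions overlap little. Let $E'/E$ be the unramified abelian extension with group $\mathcal G$. Let $\mu_m$ denote the group of $m$th roots of unity, and let $\eta_1,\dots,\eta_d$ be a basis of $U$. We only consider $n\ge4$ so large that $F\subset E(\mu_{2^n})$, and we put
$$
\Omega_n=E\big(\mu_{2^n},\,U^{1/2^n}\big).
$$
Both $E'$ and $\Omega_n$ are normal over $\Q$.

\begin{Lemma}\label{lem:kummer}
\begin{enumerate}
\item[($i$)] For each $j$ there is an automorphism $\sigma_j$ of $E(\mu_{2^n},U^{1/16})$ over $E(\mu_{2^n})$ which multiplies $\eta_j^{1/16}$ by $-1$ and fixes $\eta_i^{1/16}$ for $i\ne j$. It is central in the Galois group over $E$.
\item[($ii$)] $[\Omega_nE':\Omega_n]\ge h_q^-/4^d$.
\end{enumerate}
\end{Lemma}

\begin{proof}
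Kummer theory embeds $V=\Gal(\Omega_n/E(\mu_{2^n}))$ in $\Hom(U,\mu_{2^n})$. Suppose that $\sigma\in\Gal(\Omega_n/E)$ raises roots of unity to the power $s$. Then conjugation by $\sigma$ acts on $V$ as multiplication by $s$ if $\sigma$ is trivial on $F$, and by $-s$ if $\sigma$ restricts to $\tau$. Since $s$ is odd, the element $\sigma_j$ of order two is central if it exists.

($i$) By Kummer theory it suffices to show that if $u\in U$ is a $16$th power in $E(\mu_{2^n})$, then $u\in U^2$. Write $u=v^{16}$ and $w=v\bar v$, so that $u=w^8$. The number $w$ is totally real, so its only possible conjugates over $L$ are $\pm w$. Hence $w^2$ is a unit of $L$, and its norm to $K$ is $\pm1$. So $w^4\in U$ and $u\in U^2$.

($ii$) Let $Q=\Gal((\Omega_n\cap E')/E)$. The extension $E(\mu_{2^n})/E$ is totally ramified above $2$, so $V$ maps onto $Q$. The automorphisms of $E(\mu_{2^n})$ raising roots of unity to the powers $1\pm q$ fix $E$ and restrict to $\tau$. As $Q$ is abelian, it is killed by $2+q$ and by $2-q$, hence by $4$. It has at most $d$ generators, so $|Q|\le4^d$. Now use \eqref{eq:G}.
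\end{proof}

\subsection{The prime factors of a random ideal}
Fix $q$ and let $X\to\infty$; implied constants may depend on $q$. Put
$$
\ell=\log\log X,\qquad Y=\exp\exp\sqrt\ell,\qquad Z=X^{1/\ell}.
$$
Call a prime of $E$ \emph{medium} if it has degree one and its norm lies in $[Y,Z]$. The \emph{weight} of a set of primes is the sum of the reciprocals of their norms. Let $\Prob$ be the uniform probability on the integral ideals $\fa$ that are prime to $\bar\fa$, trivial in $\mathcal G$, and of norm at most $X$.

\begin{Lemma}\label{lem:poisson}
\begin{enumerate}
\item[($i$)] For every integral ideal $\fd$ one has $\Prob(\fd\mid\fa)\ll1/\Nm\fd$.
\item[($ii$)] Let $\mathcal P$ be a set of medium primes whose weight $\Lambda$ stays bounded as $X\to\infty$, and fix $r\ge0$. Uniformly for distinct $\fp_1,\dots,\fp_r\in\mathcal P$, the probability that these are exactly the primes of $\mathcal P$ dividing $\fa$ is at most
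$$
\frac{e^{-\Lambda}+o(1)}{\Nm\fp_1\cdots\Nm\fp_r}.
$$
\end{enumerate}
\end{Lemma}

\begin{proof}
The number of integral ideals of norm at most $x$ with a given class in $\mathcal G$ is asymptotic to $cx$, where $c>0$ does not depend on the class. Every integral ideal is uniquely the product of an invariant ideal and an ideal prime to its conjugate. The invariant integral ideals $\fc$ form a free commutative monoid, with M\"obius function $\nu$ say. The sum $\sum1/\Nm\fc$ converges, so $c'=\sum\nu(\fc)/\Nm\fc$ is positive. The number of ideals $\fa$ divisible by $\fd$ is
$$
\sum_{\fc}\nu(\fc)\,\#\big\{\mathfrak e\text{ trivial in }\mathcal G\ :\ \lcm(\fc,\fd)\mid\mathfrak e,\ \Nm\mathfrak e\le X\big\}.
$$
Let $\fd$ be a product of boundedly many distinct medium primes, no two of them complex conjugate. The terms with $\fc$ not prime to $\fd$ contribute $O(X/(Y\,\Nm\fd))$. Since $X/\Nm\fd\to\infty$, dominated convergence shows that the others contribute $(cc'+o(1))X/\Nm\fd$. The case $\fd=(1)$ shows that there are $\gg X$ ideals $\fa$, which gives ($i$). For general $\fd$ of this form we get
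$$
\Prob(\fd\mid\fa)=(1+o(1))/\Nm\fd .
$$

In ($ii$) we may assume that no two $\fp_i$ are conjugate, as otherwise the probability is zero. Apply inclusion--exclusion to the other primes of $\mathcal P$, truncated at an even order $2m$. Tuples with a repeated prime or a conjugate pair have total weight $o(1)$. So the probability is at most
$$
\frac1{\Nm\fp_1\cdots\Nm\fp_r}\Big(\sum_{j=0}^{2m}\frac{(-\Lambda)^j}{j!}+o(1)\Big).
$$
Since $m$ is arbitrary and $\Lambda$ is bounded, ($ii$) follows.
\end{proof}

\begin{Lemma}\label{lem:cheb}
Suppose that $2^n\ll\ell^2$, and let $\Gamma=\Gal(\Omega_nE'/E)$. Uniformly over the conjugacy classes $\mathcal K$ of $\Gamma$, the medium primes with Frobenius class $\mathcal K$ have weight $(1+o(1))\,\ell\,|\mathcal K|/|\Gamma|$.
\end{Lemma}

\begin{proof}
Let $m$ be the degree and $D$ the absolute discriminant of $\Omega_nE'$ over $\Q$. By Lagarias and Odlyzko \cite[Theorems~1.3 and~1.4]{LO}, if $\log x\ge10m(\log D)^2$, then the number of primes of norm at most $x$ with Frobenius class $\mathcal K$ is
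$$
\frac{|\mathcal K|}{|\Gamma|}\Li(x)+O\Big(\Li(x^\beta)+x\exp\big(-c_1\sqrt{(\log x)/m}\,\big)\Big).
$$
Here $c_1>0$ is absolute and, the field being normal over $\Q$, one has $1-\beta\gg\min\{1/\log D,\,D^{-1/m}\}$. In our case $m\le\ell^{O(1)}$. Only primes dividing $q$ ramify, so $D^{1/m}\le qm$ by \cite[Proposition~6]{Se}. Since $\log Y=e^{\sqrt\ell}$ exceeds every power of $\ell$, the error terms are negligible for $x\ge Y$. So are the primes of degree greater than one. The lemma follows by partial summation, as $\log\log Z-\log\log Y\sim\ell$.
\end{proof}

\subsection{The density of the periodic expansions}

\begin{proof}[Proof of Theorem~\ref{th:metric}]
By Lemma~\ref{lem:free} it suffices to bound the probability that $x_t$ is not free. Fix $0<\delta<1$. Define $k$ by $\delta\ell\le2^k<2\delta\ell$, and put $n=2k$. Call a prime $\fp$ of $E$ \emph{high} if $2^k$ divides $(\Nm\fp)^2-1$. Since $\Nm\fP-1$ divides $(\Nm\fp)^2-1$, we have
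\begin{equation}\label{eq:low}
U^{2^k}\subset U_\fp\qquad\text{if $\fp$ is not high.}
\end{equation}
Let $\mathcal P$ be the set of high medium primes for which $2^n$ does not divide $(\Nm\fp)^2-1$. By the Brun--Titchmarsh inequality its weight $\Lambda$ is $O(1/\delta)$.

\smallskip
\emph{Step 1: the high primes outside $\mathcal P$.}
Consider the high primes of degree one and norm at most $X$. By Brun--Titchmarsh, those of norm below $Y$ have weight $O(2^{-k}\sqrt\ell)$, those of norm above $Z$ have weight $O(2^{-k}\log\ell)$, and those with $2^n\mid(\Nm\fp)^2-1$ have weight $O(2^{-n}\ell)$. All three bounds are $o(1)$. The high primes of larger degree also have weight $o(1)$, since they contribute a tail of a convergent series. Moreover $\sum_{\fp\in\mathcal P}(\Nm\fp)^{-2}=o(1)$. By Lemma~\ref{lem:poisson}($i$), with probability $1-o(1)$ every high prime dividing $\fa$ lies in $\mathcal P$ and divides $\fa$ exactly once.

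\smallskip
\emph{Step 2: condition \eqref{eq:deep}.}
Let $\mathcal P_j$ be the set of primes in $\mathcal P$ whose Frobenius in $E(\mu_{2^{k+4}},U^{1/16})/E$ is the element $\sigma_j$ of Lemma~\ref{lem:kummer}. This extension has degree $O(2^k)$. By Lemma~\ref{lem:cheb} and Step~1, the weight of $\mathcal P_j$ is at least $c_2/\delta$, where $c_2>0$ depends only on $q$. By Lemma~\ref{lem:poisson}($ii$) with $r=0$, the ideal $\fa$ has a prime factor in every $\mathcal P_j$, except with probability at most $de^{-c_2/\delta}+o(1)$.

We claim that \eqref{eq:deep} then holds. Let $\epsilon\ne1$ lie in $\bigcap_{\fp\mid\fa}U_\fp$, and write $\epsilon=\epsilon_0^{2^v}$ with $\epsilon_0\in U\setminus U^2$. Some $\eta_j$ occurs in $\epsilon_0$ to an odd power. Take $\fp\in\mathcal P_j$ dividing $\fa$. Then
$$
\Nm\fp\equiv1\pmod{2^{k+4}},\qquad\epsilon_0^{(\Nm\fp-1)/16}\equiv-1\pmod\fP .
$$
So the order of $\epsilon_0$ modulo $\fP$ is divisible by $2^{k+1}$. Since $\epsilon$ has odd order, $v\ge k+1$, as claimed.

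\smallskip
\emph{Step 3: the classes in $\mathcal G$.}
Call a tuple $(\fp_1,\dots,\fp_r)\in\mathcal P^r$ \emph{bad} if there is an $\epsilon\in U$ with $\epsilon^2\in\bigcap_iU_{\fp_i}$, such that the set $I=\{i\mid\epsilon\notin U_{\fp_i}\}$ is nonempty and $\prod_{i\in I}\fp_i$ is trivial in $\mathcal G$. Suppose that $\fa$ avoids the exceptional events of Steps 1 and~2, and that $x_t$ is not free. By Proposition~\ref{prop:class} and \eqref{eq:low}, the primes of $\mathcal P$ dividing $\fa$ then form a bad tuple.

Define the \emph{type} of a medium prime to be its Frobenius class in $\Gal(\Omega_n/E)$. The type determines whether the prime lies in $\mathcal P$. For $\fp\in\mathcal P$ it also determines $U_\fp$, because $2^n\nmid\Nm\fP-1$, so that $U_\fp$ consists of the elements of $U$ that are $2^n$th powers modulo $\fP$. Each element of $\Gal(\Omega_n/E)$ has $[\Omega_nE':\Omega_n]$ extensions to $\Omega_nE'$, and these have distinct restrictions to $E'$. So by Lemmas~\ref{lem:kummer}($ii$) and~\ref{lem:cheb}, among the primes of a given type, those with a given class in $\mathcal G$ carry at most a fraction $(1+o(1))4^d/h_q^-$ of the weight.

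Fix the types of $\fp_1,\dots,\fp_r$. This fixes the groups $U_{\fp_i}$. The set $I$ depends only on the image of $\epsilon$ in the $2$-torsion subgroup of $U/\bigcap_iU_{\fp_i}$, so there are at most $2^d$ possibilities for $I$. For a given nonempty $I$, the triviality of $\prod_{i\in I}\fp_i$ prescribes the class of one prime in terms of the others. Summing over $I$ and over the types, we find
$$
\sum_{(\fp_1,\dots,\fp_r)\text{ bad}}\frac1{\Nm\fp_1\cdots\Nm\fp_r}\le(1+o(1))\,\frac{8^d}{h_q^-}\,\Lambda^r .
$$

Now fix $r_0$. By Lemma~\ref{lem:poisson}($i$), the probability that more than $r_0$ primes of $\mathcal P$ divide $\fa$ is $O(\Lambda/r_0)$. By Lemma~\ref{lem:poisson}($ii$), we conclude that
$$
\Prob(x_t\text{ is not free})\le\frac{8^d}{h_q^-}\sum_{r\le r_0}e^{-\Lambda}\frac{\Lambda^r}{r!}+O\Big(\frac1{\delta r_0}\Big)+de^{-c_2/\delta}+o(1).
$$
The sum over $r$ is at most $1$. Let $X\to\infty$, then $r_0\to\infty$, and finally $\delta\to0$. Since $d=\varphi(q)/2$, the theorem follows.
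\end{proof}

\begin{Remark}
For $x\in\lambda\Q(\lambda^2)$ one has $x^*=x$. The second fixed point of a hyperbolic element fixing $x$ is then no longer prescribed, and Proposition~\ref{prop:second} has no counterpart. This is why the odd indices remain out of reach.
\end{Remark}

\end{document}
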